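\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{Return Probability on Self-Similar Branch Groups and Spectral Dimension of the Associated Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Fol}{\text{\rm F\o l}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
The return probability and the F\o lner function are basic quasi-isometry invariants of amenable groups. We prove that the return probability of the first Grigorchuk group decays like $\exp(-n^{1/2})$, and that its F\o lner function is $\exp(n^{2+o(1)})$. For a class of self-similar groups, we express both exponents by a spectral dimension defined from $2$-energies on a sequence of infinite graphs. The class contains the Basilica group, whose exponents are $2/3$ and $4$, the Hanoi Towers group and the Gupta--Sidki groups.
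\end{abstract}

\tableofcontents

\section{Introduction}
The return probability of a random walk and the F\o lner function measure how amenable a finitely generated group is. They have been computed for many solvable groups and wreath products. For the classical groups acting on rooted trees, the known upper and lower bounds have different exponents. Our aim is to find the true exponents and to relate them to a spectral dimension.

\begin{defi}[Return probability, F\o lner function]
Let $G$ be a group with a finite symmetric generating set $S$, and let $\mu$ be a symmetric probability measure whose support is finite and generates $G$. We set $p_{2n}=\mu^{*2n}(1)$ and
\[\Fol(n)=\inf\{\#A\mid A\subseteq G,\ 0<\#A<\infty,\ \#(sA\triangle A)\le \#A/n\text{ for all }s\in S\}.\]
\end{defi}

\begin{defi}[Self-similar group]
Let $X$ be a finite alphabet and let $X^*$ be the rooted tree of finite words. For an automorphism $g$ of $X^*$ and $v\in X^*$, the section $g|_v$ is defined by $g(vw)=g(v)g|_v(w)$. We write $v*g$ for the automorphism which sends $vw$ to $vg(w)$ and fixes all words outside $vX^*$.

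A group $G$ of automorphisms of $X^*$ is self-similar if it contains all sections of its elements. It is regular branch if, in addition, it has a subgroup $K$ of finite index with $x*K\subseteq K$ for all $x\in X$. (Transitivity on the levels is usually required as well, but we will not need it.)
\end{defi}

\begin{ex}[First Grigorchuk group]\label{exintro}
Let $X=\{0,1\}$ and let $a$ change the first letter of a word. Write $g=(g|_0,g|_1)$ when $g$ fixes both letters. The first Grigorchuk group is generated by $a$ and
\[b=(a,c),\qquad c=(a,d),\qquad d=(1,b).\]
\end{ex}

This was the first example of a group of intermediate growth; see~\cite{Gri} for a survey, which also discusses return probabilities and F\o lner functions. Erschler and Zheng~\cite{EZ} showed that its volume growth is $\exp(n^{\alpha+o(1)})$ with $\alpha\approx0.767$, but the growth determines neither of our two invariants.

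Lower bounds for $p_{2n}$ on self-similar groups go back to Bartholdi and Vir\'ag~\cite{BV}, who obtained $\exp(-Cn^{2/3})$ for the Basilica group. Their method was developed into an entropy argument in~\cite{Kai,BKN} (see also~\cite{MB}), which gives the exponent $1/2$ for the Grigorchuk group. Matte Bon, Nekrashevych and Zheng~\cite{MNZ} extended the entropy approach to all contracting groups whose limit space has Ahlfors regular conformal dimension less than $2$. They point out that the best known lower bounds for $p_{2n}$ all come from entropy, and pose the problem of finding sharper ones, even for the Basilica group.

Upper bounds have been obtained from volume growth, or from arguments modelled on lamplighter groups; see~\cite{Bri,EZ2,SZ}. To our knowledge, for the Grigorchuk group these do not go beyond $p_{2n}\le\exp(-cn^{1/3})$ and $\Fol(n)\ge\exp(cn)$. Our first result closes these gaps.

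\begin{thm}[Theorem \ref{sharp} and Corollary \ref{corex}]\label{thintro1}
For the first Grigorchuk group and any $\mu$ as above, there is $C>0$ such that
\[C^{-1}\exp(-Cn^{1/2})\le p_{2n}\le C\exp(-C^{-1}n^{1/2})\quad\text{for all }n\ge1.\]
Moreover, $\Fol(n)=\exp(n^{2+o(1)})$.
\end{thm}

The general result uses an idea from analysis on metric spaces. Kigami~\cite{Kig} characterized the Ahlfors regular conformal dimension by $p$-energies of cutoff functions on successive approximations of a space, and defined a $p$-spectral dimension from their rate of decay. Sasaya~\cite{Sas} carried this theory over to infinite graphs. He also showed how to read off the exponent of the return probability from $2$-energies when matching resistance estimates hold.

We follow this scheme. It does not apply directly to the Cayley graph, which is not volume doubling. We therefore use a sequence of infinite graphs $Y_k$, in which every vertex of the Cayley graph is replaced by a tile with $\#X^k$ vertices. Let $\E_k$ be the $2$-energy of a cutoff function around a tile, and let $\R_k$ be the resistance between neighboring tiles (Definition~\ref{defE}). It turns out that the resulting spectral dimension controls $\log p_{2n}$ rather than $p_{2n}$.

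\begin{thm}[Theorem \ref{main}]\label{thintro2}
Let $G$ be an infinite, finitely generated, regular branch group, and let $N=\#X$. Suppose that $\E_k=R^{-k+o(k)}$ and $\R_k=R^{k+o(k)}$ for some $R>1$, and set $d^S=2\log N/\log(NR)$. Then
\[p_{2n}=\exp\bigl(-n^{d^S/2+o(1)}\bigr),\qquad \Fol(n)=\exp\bigl(n^{2d^S/(2-d^S)+o(1)}\bigr).\]
\end{thm}

Theorem \ref{main} needs only a weaker branching condition, which the Basilica group satisfies. It yields the following exponents.
\begin{center}
\begin{tabular}{l|c|c}
Group & Return probability & F\o lner function\\ \hline
First Grigorchuk & $1/2$ & $2$\\
Basilica & $2/3$ & $4$\\
Hanoi Towers, three pegs & $\log3/\log5$ & $2\log3/\log(5/3)$\\
Gupta--Sidki, odd prime $N$ & $\log N/\log(3N/2)$ & $2\log N/\log(3/2)$
\end{tabular}
\end{center}
In particular, the exponent of Bartholdi and Vir\'ag cannot be improved. This answers the problem of~\cite{MNZ} for the Basilica group at the level of exponents. We remove the term $o(1)$ only for the return probability of the Grigorchuk group.

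The new part is the upper bound for $p_{2n}$ and the lower bound for $\Fol(n)$. Given an almost invariant function on $G$, we average it over the subgroup acting trivially on $vX^*$, and restrict it to a coset of a subgroup acting only on $vX^*$. For a suitable $v\in X^k$, this divides the entropy by about $N^k$ and multiplies the gradient by only about $\R_k^{1/2}$.

Several ingredients are borrowed. Passing from almost invariant vectors to a cocycle, and splitting a cocycle along commuting subgroups, are ideas from rigidity theory; see Shalom~\cite{Sha} and, for Banach spaces,~\cite{BFGM,BRS}. Test functions of product form were used for amenability in~\cite{JM,JNS}. The operator in Section 6 is a variant of the self-similar random walk of Kaimanovich~\cite{Kai}.

Section 2 collects notation and standard tools. Section 3 introduces the graphs $Y_k$ and proves one estimate with $\E_k$ and one with $\R_k$. The general theorem is proved in Section 4 and applied to examples in Section 5. Section 6 contains the sharp estimate for the Grigorchuk group.

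\section{Notation and known results}
\subsection{Basic notation}
\begin{itemize}
\item If a group $\Gamma$ acts on a set $\Omega$ and $\xi$ is a function on $\Omega$, then $(g\xi)(x)=\xi(g^{-1}x)$. For a finitely supported function $\nu$ on $\Gamma$ we set $\nu\xi=\sum_g\nu(g)g\xi$, and likewise in any linear representation. Groups and their subgroups act on the group by left multiplication.
\item $G$ is an infinite self-similar group over $X$, and $N=\#X\ge2$. Sections satisfy $(gh)|_v=g|_{h(v)}h|_v$.
\item $S$ is a finite symmetric generating set of $G$ with $1\notin S$. The word length is $|g|$, and $G_r=\{g\mid |g|\le r\}$.
\item $\mu_S$ is the measure with $\mu_S(1)=1/2$ and $\mu_S(s)=1/(2\#S)$ for $s\in S$. As an operator on $\ell^2(G)$ it satisfies $0\le\mu_S\le1$ and
\begin{equation}\label{dirichlet}
\ip{(1-\mu_S)\xi}{\xi}=\frac1{4\#S}\sum_{s\in S}\|s\xi-\xi\|_2^2.
\end{equation}
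\end{itemize}

Pittet and Saloff-Coste~\cite{PS} proved that, up to multiplying $p_{2n}$ and $n$ by constants, $p_{2n}$ does not depend on $\mu$ and is a quasi-isometry invariant of finitely generated groups. So we may choose $\mu$ freely in each proof. Unless stated otherwise, $\mu=\mu_S$.

\subsection{Entropy along cosets}
Let $\Gamma$ be a group, $M\le\Gamma$, and let $m:\Gamma\to[0,\infty)$ be finitely supported. We set
\[H_M(m)=\sum_{x:\,m(x)>0}m(x)\log\frac{m(Mx)}{m(x)}.\]
If $m$ is the law of a random element $Z$, this is the conditional entropy $H(Z\mid MZ)$. The Shannon entropy of $Z$ is denoted by $H(m)$.

\begin{lem}\label{ent}
Let $m$ be a finitely supported probability measure on $\Gamma$.
\begin{enumerate}
\item If $0\le m'\le m$, then $H_M(m')\le H_M(m)$.
\item If $\nu$ is a finitely supported probability measure on the centralizer of $M$, then $H_M(\nu m)\le H_M(m)+H(\nu)$.
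\item If $M_1,\dots,M_n\le\Gamma$ generate their direct product, then $\sum_iH_{M_i}(m)\le H(m)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The derivative of $H_M$ with respect to $m(x)$ is $\log(m(Mx)/m(x))\ge0$.

(2) Let $Z$ and $W$ be independent, with laws $m$ and $\nu$. Then
\[H(WZ\mid MWZ)\le H(W)+H(WZ\mid MWZ,W)=H(W)+H(Z\mid MZ).\]

(3) Fix representatives of the cosets $M_1\cdots M_nx$, and write $Z=Z_1\cdots Z_nZ_0$, where $Z_i\in M_i$ for $i\ge1$ and $Z_0$ is a representative. Knowing $M_iZ$ is the same as knowing $(Z_j)_{j\ne i}$. Thus $H_{M_i}(m)\le H(Z_i\mid Z_0,\dots,Z_{i-1})$, and the chain rule gives the claim.
\end{proof}

\subsection{Isometric representations on $L^q$-spaces}
Let $1<q\le2$ and let $V$ be a real $L^q$-space. Recall that an ultrapower of $\ell^q$ is such a space. We use two known results.

\begin{thm}[\cite{BCL}]\label{convex}
For $x,y\in V$, $\|x+y\|^2+\|x-y\|^2\ge2\|x\|^2+2(q-1)\|y\|^2$.
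\end{thm}

\begin{thm}[\cite{AB}]\label{ergodic}
Let a group $M$ act on $V$ by linear isometries. For each $x\in V$, the closed convex hull of $Mx$ contains exactly one $M$-fixed vector $P_Mx$. The map $P_M$ is a linear projection of norm at most $1$.
\end{thm}

Let $M$ and $M'$ be subgroups of a group $\Gamma$ which acts on $V$ by linear isometries. The uniqueness in Theorem \ref{ergodic} gives the following rules.
\begin{itemize}
\item $P_Mg=P_M$ for $g\in M$, and $P_MP_{M'}=P_M$ if $M'\le M$.
\item $gP_Mg^{-1}=P_{gMg^{-1}}$ for $g\in\Gamma$.
\item If $M$ and $M'$ commute, then $P_M$ commutes with $M'$ and with $P_{M'}$.
\end{itemize}

\begin{lem}\label{proj}\hspace{0pt}
\begin{enumerate}
\item $\|x-P_Mx\|^2\le\frac2{q-1}(\|x\|^2-\|P_Mx\|^2)$ for all $x\in V$.
\item For $x_1,\dots,x_n\in V$ and $\epsilon>0$, there is a finitely supported probability measure $\nu$ on $M$ with $\|\nu x_i-P_Mx_i\|<\epsilon$ for all $i$.
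\end{enumerate}
\end{lem}
\begin{proof}
(1) Apply Theorem \ref{convex} to $(x+P_Mx)/2$ and $(x-P_Mx)/2$. The first of these vectors is mapped to $P_Mx$ by $P_M$, so its norm is at least $\|P_Mx\|$.

(2) Choose $\nu_1,\dots,\nu_n$ successively so that $\|\nu_i\cdots\nu_1x_i-P_Mx_i\|<\epsilon$, and let $\nu=\nu_n*\cdots*\nu_1$.
\end{proof}

\section{Energies on the associated infinite graphs}
\begin{defi}[Associated graphs]
For $k\ge0$, let $G$ act on $Y_k=X^k\times G$ by
\[g\cdot(v,h)=(g(v),\,g|_vh).\]
We regard $Y_k$ as a graph by joining $y$ to $s\cdot y$ for $s\in S$. The set $X^k\times\{h\}$ is called the tile of $h$. For $U\subseteq Y_k$ and $\eta:Y_k\to\mathbb R$, let
\[E_U(\eta)=\frac12\sum_{s\in S}\ \sum_{y\in U,\ s\cdot y\in U}(\eta(s\cdot y)-\eta(y))^2.\]
\end{defi}
The graph $Y_0$ is the Cayley graph, and the right translations $(v,h)\mapsto(v,hg)$ are automorphisms of $Y_k$. For contracting groups, these graphs approximate the limit $G$-space of~\cite{Nek}.

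\begin{defi}[Energy, resistance and spectral dimensions]\label{defE}
Fix $r\ge1$ and let
\[\E_k=\inf\{E_{Y_k}(\eta)\mid \eta=1\text{ on }X^k\times\{1\},\ \eta=0\text{ outside }X^k\times G_r\}.\]
Let $\R_k\in[1/\#S,\infty]$ be the least constant such that
\begin{equation}\label{res}
(\eta(v,s)-\eta(v,1))^2\le\R_kE_{X^k\times G_r}(\eta)
\end{equation}
for all $\eta:Y_k\to\mathbb R$, $v\in X^k$ and $s\in S$. Thus $\R_k$ is the largest effective resistance between $(v,1)$ and $(v,s)$ inside $X^k\times G_r$. We set
\[\rho_\E=\liminf_{k\to\infty}\frac{-\log\E_k}{k\log N},\qquad \rho_\R=\liminf_{k\to\infty}\frac{\log\R_k}{k\log N},\]
and $d^S_\E=2/(1+\rho_\E)$, $d^S_\R=2/(1+\rho_\R)$.
\end{defi}

\begin{rem}
We have $d^S_\E=2\log N/(\log N-\log\limsup_k\E_k^{1/k})$. This is the formula for the upper $2$-spectral dimension in~\cite{Kig,Sas}, with tiles in place of the cells of a partition. For the relation between such energies and the conformal dimension of the limit space, see~\cite{MNZ,Nek26}.
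\end{rem}

We first use $\E_k$ to construct almost invariant functions on $G$. In the examples, this recovers the exponents given by the entropy method.

\begin{prop}\label{upper}
There is $C>0$ such that for all $k,n\ge1$,
\begin{enumerate}
\item $-\log p_{2n}\le CN^k+2n\E_k$,
\item $\log\Fol(n)\le CN^k$ whenever $8\#S\,n^2\E_k\le1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\eta\ge0$ attain $\E_k$, and put $u(v,h)=\eta(v,h)/\|\eta(v,\cdot)\|_2$. The denominators are at least $1$, and radial projection onto the unit sphere is $1$-Lipschitz outside the open unit ball. Hence $E_{Y_k}(u)\le\E_k$.

Let $W\ge G$ be the group of all automorphisms of $X^*$ whose sections at level $k$ lie in $G$. An element of $W$ is given by one of $L\le(N!)^{N^k}$ possible permutations of $X^k$, together with an arbitrary family of sections. Define
\[\Phi(w)=\prod_{v\in X^k}u(w(v),w|_v)\qquad(w\in W).\]
Summing over the sections for each fixed permutation, we get $\|\Phi\|_2^2=L$ and
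\[\ip{s^{-1}\Phi}{\Phi}=L\prod_{v\in X^k}\theta_{s,v},\qquad \theta_{s,v}=\sum_{h\in G}u(s\cdot(v,h))u(v,h)\in[0,1].\]
Since $1-\prod_v\theta_{s,v}\le\sum_v(1-\theta_{s,v})$, it follows that
\[\sum_{s\in S}\|s\Phi-\Phi\|_2^2\le2E_{Y_k}(u)\|\Phi\|_2^2.\]
The support of $\Phi$ has at most $L(\#G_r)^{N^k}$ elements. Restricting $\Phi$ to a suitable coset $Gw$ and normalizing, we obtain $\xi:G\to[0,\infty)$ with
\[\|\xi\|_2=1,\qquad \#\operatorname{supp}\xi\le e^{CN^k},\qquad\sum_{s\in S}\|s\xi-\xi\|_2^2\le2\E_k.\]

(1) By \eqref{dirichlet} and $\xi\ge0$, we have $\ip{\mu_S\xi}{\xi}\ge\max\{1/2,1-\E_k/2\}\ge e^{-\E_k}$. The inequalities of Jensen and Minkowski give
\[e^{-2n\E_k}\le\|\mu_S^n\xi\|_2^2\le p_{2n}\|\xi\|_1^2\le p_{2n}e^{CN^k}.\]

(2) By the Cauchy--Schwarz inequality, $\sum_s\|s\xi^2-\xi^2\|_1\le2(2\#S\,\E_k)^{1/2}\le1/n$. By the co-area formula, some nonempty set $A=\{\xi^2>t\}$ with $t\ge0$ satisfies $\sum_s\#(sA\triangle A)\le\#A/n$.
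\end{proof}

Next we use $\R_k$ to estimate cocycles. For $v\in X^k$, let $I_v$ be the subgroup of $G$ fixing every word outside $vX^*$, and let $O_v$ be the subgroup fixing every word in $vX^*$. These two subgroups commute, and $I_w\le O_v$ for $w\in X^k\setminus\{v\}$. Also, $O_v$ is the stabilizer of $(v,1)\in Y_k$.

\begin{prop}\label{cocycle}
Let $G$ act by linear isometries on an $L^q$-space $V$, where $1<q\le2$. Let $\beta:G\to V$ satisfy $\beta(gh)=\beta(g)+g\beta(h)$, and $\|\beta(s)\|\le1$ for $s\in S$. If $v\in X^k$, $g\in G$ and $v*g\in[I_v,I_v]$, then
\[\|P_{O_v}\beta(v*g)\|\le C_0|g|\R_k^{1/2},\qquad\text{where }C_0=\Bigl(\frac{\#S\,\#G_r}{q-1}\Bigr)^{1/2}.\]
\end{prop}
\begin{proof}
We may assume $\R_k<\infty$. For $w\in X^k$ let $T_w=(1-P_{I_w})P_{O_w}$. Then $hT_wh^{-1}=T_{h(w)}$ for $h\in G$.

\textbf{Step 1. A Bessel inequality.} We claim that
\begin{equation}\label{bessel}
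\sum_{w\in X^k}\|T_wx\|^2\le\frac2{q-1}\|x\|^2\qquad(x\in V).
\end{equation}
Enumerate $X^k$ as $w_1,w_2,\dots$, and set $x_0=x$ and $x_j=P_{I_{w_j}}x_{j-1}$. As $I_{w_i}\le O_{w_j}$ for $i<j$, we have $P_{O_{w_j}}x_{j-1}=P_{O_{w_j}}x$. Therefore $T_{w_j}x=P_{O_{w_j}}(x_{j-1}-x_j)$. By Lemma \ref{proj}(1),
\[\|T_{w_j}x\|^2\le\frac2{q-1}(\|x_{j-1}\|^2-\|x_j\|^2),\]
and summing over $j$ gives \eqref{bessel}.

\textbf{Step 2. A map on $Y_k$.} Let $o\in O_v$ and $i\in I_v$. From $\beta(io)=\beta(oi)$ we get $(i-1)\beta(o)=(o-1)\beta(i)$. Applying $P_{O_v}$ gives $(i-1)P_{O_v}\beta(o)=0$. So $P_{O_v}\beta(o)$ is fixed by $I_v$, that is, $T_v\beta(o)=0$. Since also $T_vo=T_v$, we have $T_v\beta(oh)=T_v\beta(h)$ for all $h\in G$. Consequently
\[\Psi(h\cdot(v,1))=T_v\beta(h^{-1})\qquad(h\in G)\]
is well defined on the connected component of $(v,1)$ in $Y_k$. We set $\Psi=0$ on the other components.

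If $y=h\cdot(v,1)$ and $s\in S$, then
\[\Psi(s\cdot y)-\Psi(y)=T_vh^{-1}\beta(s^{-1})=h^{-1}T_{h(v)}\beta(s^{-1}).\]
Thus $\|\Psi(s\cdot y)-\Psi(y)\|\le\|T_w\beta(s^{-1})\|$ for every $y\in\{w\}\times G$. By \eqref{bessel}, every functional $\ell\in V^*$ of norm one satisfies
\[E_{X^k\times G_rh}(\ell\circ\Psi)\le C_0^2\qquad(h\in G).\]
Applying \eqref{res} after right translation by $h$, we obtain $\|\Psi(v,sh)-\Psi(v,h)\|\le C_0\R_k^{1/2}$. As $\Psi(v,1)=0$, this gives
\[\|T_v\beta(v*g)\|=\|\Psi(v,g^{-1})\|\le C_0|g|\R_k^{1/2}.\]

\textbf{Step 3. The fixed part.} The restriction of $P_{I_v}\beta$ to $I_v$ is a homomorphism into the abelian group $V$. It therefore vanishes at $v*g$, and so $T_v\beta(v*g)=P_{O_v}\beta(v*g)$.
\end{proof}

\section{Return probability and F\o lner function of self-similar groups}
\begin{defi}[Branching condition]
We say that $G$ satisfies (B) if it has a subgroup $K$ such that
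\begin{itemize}
\item[(B1)] $x*K\subseteq K$ for all $x\in X$,
\item[(B2)] some subgroup of $K$ has a homomorphism to $G$ whose image has finite index.
\end{itemize}
\end{defi}
Every regular branch group satisfies (B), with the inclusion as the homomorphism.

\begin{thm}\label{main}
Let $G$ be an infinite, finitely generated, self-similar group satisfying {\rm(B)}. Assume that $\rho_\E>0$ and $\rho_\R<\infty$. Then
\[\frac{d^S_\R}2\le\liminf_{n\to\infty}\frac{\log(-\log p_{2n})}{\log n}\le\limsup_{n\to\infty}\frac{\log(-\log p_{2n})}{\log n}\le\frac{d^S_\E}2\]
and
\[\frac{2d^S_\R}{2-d^S_\R}\le\liminf_{n\to\infty}\frac{\log\log\Fol(n)}{\log n}\le\limsup_{n\to\infty}\frac{\log\log\Fol(n)}{\log n}\le\frac{2d^S_\E}{2-d^S_\E}.\]
\end{thm}
The assumptions of Theorem \ref{main} are in force throughout this section.

\subsection{Renormalization of an isoperimetric profile}
Fix $q\in(1,2]$. For $t\ge0$, define
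\[\Lambda_q(t)=\inf_\xi\max_{s\in S}\|s\xi-\xi\|_q,\]
where $\xi$ ranges over the finitely supported functions $G\to[0,\infty)$ with $\|\xi\|_q=1$ and $H(\xi^q)\le t$. This function is nonincreasing. Normalized indicators of F\o lner sets show that
\begin{equation}\label{folner}
\Lambda_q(\log\Fol(n))\le n^{-1/q}.
\end{equation}
By Proposition \ref{upper}(2), $\Fol(n)$ is finite, so $\Lambda_q(t)\to0$ as $t\to\infty$.

We also have $\Lambda_q(t)>0$ for every $t$. Indeed, any admissible $\xi$ has a point $x$ with $\xi(x)^q\ge e^{-t}$, and $\xi\ge\xi(x)/2$ holds at no more than $4e^t$ points. Since $G$ is infinite, some $g$ with $|g|\le4e^t+1$ satisfies $\|g\xi-\xi\|_q\ge e^{-t/q}/2$.

\begin{lem}\label{subgroup}
There is a finite set $\Sigma\subseteq[K,K]$ such that $M=\langle\Sigma\rangle$ has a homomorphism $\phi:M\to G$ whose image has finite index.
\end{lem}
\begin{proof}
By (B2), $K$ is nontrivial. Take $g_0\in K$ and $u\in X^*$ with $g_0(u)\ne u$. For $g\in K$, the commutator $(u*g)g_0(u*g)^{-1}g_0^{-1}$ lies in $[K,K]$, fixes $u$, and has section $g$ at $u$. So the homomorphism $h\mapsto h|_u$ maps a subgroup of $[K,K]$ onto $K$. By (B2), a smaller subgroup of $[K,K]$ maps onto a subgroup of finite index in $G$. The latter is finitely generated, and we let $\Sigma$ consist of lifts of its generators.
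\end{proof}

We fix $\Sigma$, $M$ and $\phi$. By (B1), $v*M\le[I_v,I_v]$ for every word $v$.

\begin{lem}\label{slice}
There is $C_1>0$ with the following property. Let $v\in X^*$ and $t,\epsilon>0$, and let $\zeta:G\to[0,\infty)$ be finitely supported, with
\[\|\zeta\|_q^q\ge\frac12,\qquad H_{v*M}(\zeta^q)\le t,\qquad\max_{\sigma\in\Sigma}\|(v*\sigma)\zeta-\zeta\|_q\le\epsilon.\]
Then $\Lambda_q(C_1(t+1))\le C_1\epsilon$.
\end{lem}
\begin{proof}
For each coset $\Omega=(v*M)x$ meeting the support of $\zeta$, let $m_\Omega=\|\zeta|_\Omega\|_q^q$. Regard $\zeta_\Omega=m_\Omega^{-1/q}\zeta|_\Omega$ as a function on $M$. Then $\sum_\Omega m_\Omega\ge1/2$, and
\[\sum_\Omega m_\Omega H(\zeta_\Omega^q)\le t,\qquad\sum_\Omega m_\Omega\sum_{\sigma\in\Sigma}\|\sigma\zeta_\Omega-\zeta_\Omega\|_q^q\le\#\Sigma\,\epsilon^q.\]
By Markov's inequality, some $\Omega$ satisfies both $H(\zeta_\Omega^q)\le6t$ and $\sum_\sigma\|\sigma\zeta_\Omega-\zeta_\Omega\|_q^q\le6\#\Sigma\,\epsilon^q$.

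Define $\psi$ on $\phi(M)$ by $\psi(g)^q=\sum_{\phi(x)=g}\zeta_\Omega(x)^q$. Then $H(\psi^q)\le6t$. By Minkowski's inequality, $\|\phi(\sigma)\psi-\psi\|_q\le\|\sigma\zeta_\Omega-\zeta_\Omega\|_q$.

Finally, let $g_1,\dots,g_l$ represent the left cosets of $\phi(M)$ in $G$, and put $\xi(g_ig)=l^{-1/q}\psi(g)$. Then $\|\xi\|_q=1$ and $H(\xi^q)\le6t+\log l$. For $s\in S$, write $sg_i=g_jh_{s,i}$ with $h_{s,i}\in\phi(M)$. We have
\[\|s\xi-\xi\|_q^q=l^{-1}\sum_i\|h_{s,i}\psi-\psi\|_q^q.\]
The elements $h_{s,i}$ are finitely many fixed words in $\phi(\Sigma)^{\pm1}$, so the lemma follows.
\end{proof}

The next proposition is the central step. The point is that $C_2$ does not depend on $k$.

\begin{prop}\label{renorm}
There is $C_2>0$ such that for every $k\ge1$ with $\R_k<\infty$, there exists $t_k>0$ with
\[\Lambda_q(C_2N^{-k}t)\le C_2\R_k^{1/2}\Lambda_q(t)\qquad\text{for all }t\ge t_k.\]
\end{prop}
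\begin{proof}
Set $C_3=2C_0\max_{\sigma\in\Sigma}|\sigma|$ and $C_2=2C_1\max\{1,C_3\}$. Fix $k$, and suppose that the inequality fails along a sequence $\tau_j\to\infty$. Choose $\xi_j$ admissible for $\Lambda_q(\tau_j)$, with
\[\epsilon_j:=\max_{s\in S}\|s\xi_j-\xi_j\|_q\le2\Lambda_q(\tau_j).\]
Then $0<\epsilon_j\to0$. The subgroups $v*M$, $v\in X^k$, generate their direct product. By Lemma \ref{ent}(3), after passing to a subsequence there is $v\in X^k$ such that
\begin{equation}\label{goodv}
H_{v*M}(\xi_j^q)\le N^{-k}\tau_j\qquad\text{for all }j.
\end{equation}

Let $V$ be the ultrapower of $\ell^q(G)$ along a free ultrafilter. For $g\in G$, let $\beta(g)\in V$ be the class of the bounded sequence $(g\xi_j-\xi_j)/\epsilon_j$. Proposition \ref{cocycle} applies to $\beta$. Together with Lemma \ref{proj}(2), it gives a finitely supported probability measure $\nu$ on $O_v$ such that
\[\|\nu\beta(v*\sigma)\|<C_3\R_k^{1/2}\qquad\text{for all }\sigma\in\Sigma.\]
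Put $\zeta_j=\nu\xi_j$. Since $\nu$ commutes with $v*M$, for infinitely many $j$ we have
\[\max_{\sigma\in\Sigma}\|(v*\sigma)\zeta_j-\zeta_j\|_q\le C_3\R_k^{1/2}\epsilon_j.\]
The measure $\nu$ does not depend on $j$, so $\|\zeta_j-\xi_j\|_q\to0$. Moreover, $\zeta_j^q\le\nu(\xi_j^q)$ by Jensen's inequality. Hence Lemma \ref{ent}(1), (2) and \eqref{goodv} give
\[H_{v*M}(\zeta_j^q)\le N^{-k}\tau_j+H(\nu).\]
For large $j$ we have $H(\nu)+1\le N^{-k}\tau_j$ and $\|\zeta_j\|_q^q\ge1/2$. By Lemma \ref{slice}, for infinitely many $j$,
\[\Lambda_q(C_2N^{-k}\tau_j)\le\Lambda_q(2C_1N^{-k}\tau_j)\le C_1C_3\R_k^{1/2}\epsilon_j\le C_2\R_k^{1/2}\Lambda_q(\tau_j).\]
This contradicts the choice of $\tau_j$.
\end{proof}

\begin{cor}\label{profile}
For every $\rho>\rho_\R$, there is $c>0$ such that $\Lambda_q(t)\ge c(1+t)^{-\rho/2}$ for all $t\ge0$.
\end{cor}
\begin{proof}
By the definition of $\rho_\R$, we can choose $k$ such that $L=N^k/C_2>1$ and $C_2\R_k^{1/2}\le L^{\rho/2}$. Then $t^{\rho/2}\Lambda_q(t)\ge(t/L)^{\rho/2}\Lambda_q(t/L)$ for $t\ge t_k$. We iterate this until the argument lies in $[t_k/L,t_k)$, and use that $\Lambda_q\ge\Lambda_q(t_k)>0$ on $[0,t_k]$.
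\end{proof}

\subsection{Spectral dimensions and the two exponents}
\begin{proof}[Proof of Theorem \ref{main}]
If $d^S=2/(1+\rho)$, then $d^S/2=1/(1+\rho)$ and $2d^S/(2-d^S)=2/\rho$.

Let $0<\rho<\rho_\E$, so that $\E_k=O(N^{-\rho k})$. Taking $N^k$ of order $n^{1/(1+\rho)}$ in Proposition \ref{upper}(1) gives $-\log p_{2n}=O(n^{1/(1+\rho)})$. Taking $N^k$ of order $n^{2/\rho}$, with a large constant, in Proposition \ref{upper}(2) gives $\log\Fol(n)=O(n^{2/\rho})$. Letting $\rho\uparrow\rho_\E$ proves both upper bounds.

Now let $\rho>\rho_\R$. By \eqref{folner} and Corollary \ref{profile},
\[1+\log\Fol(n)\ge c'n^{2/(q\rho)}\]
for some $c'>0$ depending on $q$ and $\rho$. Letting $q\downarrow1$ and $\rho\downarrow\rho_\R$ proves the lower bound for the F\o lner function.

For the return probability we take $q=2$ and use Nash's classical argument. Let $h_n=-\log p_{2n}$ and $\xi_n=p_{2n}^{-1/2}\mu_S^{*n}$, a unit vector in $\ell^2(G)$. By Jensen's inequality, $H(\xi_n^2)\le2\log\|\xi_n\|_1=h_n$. Using $0\le\mu_S\le1$ and \eqref{dirichlet}, we get
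\[h_{n+1}-h_n\ge1-\frac{p_{2n+2}}{p_{2n}}=\ip{(1-\mu_S^2)\xi_n}{\xi_n}\ge\frac{\Lambda_2(h_n)^2}{4\#S}\ge c''(1+h_n)^{-\rho}.\]
Since $h_n$ is increasing and $h_0=0$, summation gives $h_n\ge c''n(1+h_n)^{-\rho}$. Thus $(1+h_n)^{1+\rho}\ge c''n$, and we let $\rho\downarrow\rho_\R$.
\end{proof}

\section{Examples}
In each example we check (B), and find $R>1$ and $r$ such that
\begin{equation}\label{scaling}
\E_k=O(R^{-k}),\qquad\R_k=O(R^k).
\end{equation}
Then $\rho_\R\le\log R/\log N\le\rho_\E$, so the upper and lower bounds in Theorem \ref{main} coincide.

\begin{ex}[First Grigorchuk group, $R=2$]\label{exG}
Let $G$ be as in Example \ref{exintro}, with $S=\{a,b,c,d\}$ and $r=1$. It is regular branch over the normal closure of $(ab)^2$, and it is transitive on every level~\cite[Chapter VIII]{Har}.

Let $k\ge1$. On a word $1^j0xw\in X^k$, two of $b,c,d$ change the letter $x$ and the third does nothing, all with trivial section. The remaining words $1^k$ and $1^{k-1}0$ are fixed by $b,c,d$. The sections there are $b,c,d$ and $a,a,1$ respectively, in some order. Hence, apart from loops and double edges, each tile is a path with $2^k$ vertices. The tile of $h$ is joined to the tiles of $bh,ch,dh$ at the ends $1^k$, and to the tile of $ah$ at the ends $1^{k-1}0$. This gives $\R_k\le2^{k+1}$.

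Let $\eta=1$ on the tile of $1$. On the tile of each $s\in S$, let $\eta$ decrease linearly from $1$, at the end joined to the tile of $1$, to $0$ at the other end. Put $\eta=0$ elsewhere. Edges between different tiles carry no energy, so $\E_k=O(2^{-k})$.
\end{ex}

\begin{ex}[Basilica group, $R=\sqrt2$]
Let $X=\{0,1\}$, $S=\{a^{\pm1},b^{\pm1}\}$ and $r=2$, where
\[a(0w)=0w,\quad a(1w)=1b(w),\quad b(0w)=1w,\quad b(1w)=0a(w).\]
The subgroup $K=[G,G]$ satisfies (B1) by~\cite{GZ}. We have $b^2=(a,a)$ and $g:=ab^{-1}a^{-1}b=(b^{-1},b)\in K$. So $g^2$ and $1*g$ belong to $K$ and fix the word $11$, where their sections are $a$ and $b$. This proves (B2).

Write $Y_{k+1}=X\times Y_k$, and identify $y\in Y_k$ with $(1,y)$. Then $Y_{k+1}$ arises from $Y_k$ by the following substitution.
\begin{itemize}
\item A $b$-edge $y\to b\cdot y$ becomes an $a$-edge.
\item An $a$-edge $y\to a\cdot y$ becomes two consecutive $b$-edges. The new vertex $(0,a\cdot y)$ between them carries an $a$-loop.
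\end{itemize}
After $j$ steps, an edge becomes a path of length $2^{\lfloor j/2\rfloor}$ or $2^{\lceil j/2\rceil}$, together with finite graphs, each attached at a single interior vertex. All the new vertices lie in the tile of the terminal vertex of the edge.

Let $v=x_1\cdots x_k$ and $y_j=(1^jx_{j+1}\cdots x_k,h)$. Either $y_j=y_{j+1}$, or these vertices are the ends of an edge $(0,y)\to(1,y)$ of $Y_{k-j}$ after $j$ substitutions. So $(v,h)$ is joined to $(1^k,h)$ inside its tile by a path of length $O(2^{k/2})$. Using also the subdivided edges of $Y_0$, we get $\R_k=O(2^{k/2})$.

Extend the indicator of $G_1\subseteq Y_0$ linearly along the subdivided edges, and as a constant on each attached graph. This function is admissible for $\E_k$, so $\E_k=O(2^{-k/2})$.
\end{ex}

\begin{ex}[Hanoi Towers group, $R=5/3$]
Let $X=\{0,1,2\}$, $S=\{a_0,a_1,a_2\}$ and $r=1$, where $a_i(iw)=ia_i(w)$ and $a_i(jw)=lw$ for $\{i,j,l\}=X$. This group is regular branch over its commutator subgroup~\cite{GS}.

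A tile of level $1$ is a triangle. A tile of level $k+1$ consists of three tiles of level $k$, joined in pairs by single edges between corners. The tiles of $h$ and $a_ih$ are joined at their corners $i^k$. By the $\Delta$-$Y$ transform, a tile seen from its three corners is equivalent to a star with arms of resistance $\alpha_k$, where $\alpha_1=1/3$ and $\alpha_{k+1}=(5\alpha_k+1)/3$. Thus $\alpha_k$ is of order $(5/3)^k$.

Passing through the corners of nested subtiles, we see that the resistance from any vertex to a corner is $O(\sum_{j\le k}\alpha_j)$. Hence $\R_k=O((5/3)^k)$. To bound $\E_k$, take on the tile of $a_i$ the harmonic function with value $1$ at $i^k$ and value $0$ at the other two corners. This gives $\E_k=O((3/5)^k)$.
\end{ex}

\begin{ex}[Grigorchuk--Gupta--Sidki groups, $R=1+1/m$]\label{exGGS}
Let $N$ be an odd prime and $X=\mathbb Z/N\mathbb Z$. Let $(e_1,\dots,e_{N-1})\in X^{N-1}$ be a nonconstant vector with $m$ nonzero entries. The group $G$ is generated by
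\[a(xw)=(x+1)w,\qquad b(0w)=0b(w),\qquad b(xw)=xa^{e_x}(w)\quad(x\ne0).\]
It is regular branch over $[[G,G],G]$ by~\cite{FZ}. The Gupta--Sidki group corresponds to $(1,-1,0,\dots,0)$, so it has $m=2$. Let $A=\langle a\rangle$ and $B=\langle b\rangle$, both of order $N$. Take $S=(A\cup B)\setminus\{1\}$ and $r=3$.

Denote the averages of $\eta$ over $A$ and $B$ by $\eta_A$ and $\eta_B$, and set
\[E^\alpha(\eta)=\alpha^{-1}\|\eta-\eta_A\|_2^2+\|\eta-\eta_B\|_2^2.\]
Then $E_{Y_k}=NE^1$. For a function $\eta=(\eta_x)_{x\in X}$ on $Y_{k+1}=X\times Y_k$,
\[E^\alpha(\eta)=\alpha^{-1}\min_\zeta\sum_{x\in X}\|\eta_x-\zeta\|_2^2+\|\eta_0-(\eta_0)_B\|_2^2+\sum_{x\ne0,\ e_x\ne0}\|\eta_x-(\eta_x)_A\|_2^2.\]
We minimize this for fixed $\eta_0$. The $A$-invariant parts of $\zeta$ and of all $\eta_x$ should equal $(\eta_0)_A$. On the orthogonal complement, we have a resistance $\alpha$ in series with $m$ parallel resistances $\alpha+1$. So the minimum is $E^{\alpha'}(\eta_0)$, where $\alpha'=\alpha+(\alpha+1)/m$, and the optimal $\eta_x$ are convex combinations of $\eta_0$ and $(\eta_0)_A$. Starting from $\alpha_0=1$, after $j$ steps we get $\alpha_j=2R^j-1$.

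Extend the indicator of $BA\subseteq Y_0$ optimally to $Y_k$. This indicator is $B$-invariant, so the extension has energy $O(\alpha_k^{-1})$. Its values on the tile of $h$ are convex combinations of the initial values on $Ah$. Thus it equals $1$ on the tile of $1$ and vanishes outside $X^k\times ABA$. Hence $\E_k=O(R^{-k})$.

The same reduction applies to the finite subgraphs $X^k\times A$, if we let $B$ act trivially on $\{0^k\}\times A$. Indeed, every other $B$-orbit meeting $X^k\times A$ is contained in it. So, inside this subgraph, the resistance between $(0^jxw,h)$ and $(0^{j+1}w,h)$ is $O(\alpha_j)$, and that between two points of $\{0^k\}\times A$ is $O(\alpha_k)$. The same holds in its right translates. Finally, $(0^k,1)$ and $(0^k,s)$ are adjacent for $s\in B\setminus\{1\}$. The triangle inequality for resistance gives $\R_k=O(R^k)$.
\end{ex}

\begin{cor}\label{corex}
For the groups in Examples \ref{exG}--\ref{exGGS},
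\[\lim_{n\to\infty}\frac{\log(-\log p_{2n})}{\log n}=\frac{\log N}{\log(NR)},\qquad\lim_{n\to\infty}\frac{\log\log\Fol(n)}{\log n}=\frac{2\log N}{\log R}.\]
In particular, the first Grigorchuk group and the Gupta--Sidki groups for distinct odd primes are pairwise not quasi-isometric.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with \eqref{scaling}. The first limit is a quasi-isometry invariant by~\cite{PS}. The numbers $\log N/\log(3N/2)$, $N\ge3$, are distinct and greater than $1/2$.
\end{proof}

For the Grigorchuk group, the renormalization can be done one level at a time with summable errors. This gives the following, which is proved in Section 6.

\begin{thm}\label{sharp}
For the first Grigorchuk group, there is $C>0$ such that
\[C^{-1}\exp(-Cn^{1/2})\le p_{2n}\le C\exp(-C^{-1}n^{1/2})\quad\text{for all }n\ge1.\]
\end{thm}

\section{Proof of Theorem \ref{sharp}}
In this section $G$ is the first Grigorchuk group, and Hilbert spaces are complex. For a positive element $T$ of a group algebra $\mathbb C[\Gamma]$, acting on $\ell^2(\Gamma)$, let
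\[\N_T(\lambda)=\ip{\mathbf 1_{[0,\lambda]}(T)\delta_1}{\delta_1}.\]
This does not change if $\Gamma$ is replaced by a larger group. It equals the von Neumann dimension of the range of $\mathbf 1_{[0,\lambda]}(T)$, with respect to right translations.

\begin{lem}\label{dimension}
Let $\Gamma_0\le\Gamma$ have finite index, and let $T_0\in\mathbb C[\Gamma_0]$ and $T\in\mathbb C[\Gamma]$ be positive. Let $U\subseteq\ell^2(\Gamma_0)$ be the range of $\mathbf 1_{[0,\lambda]}(T_0)$. Suppose that $J:U\to\ell^2(\Gamma)$ is bounded, linear and injective, commutes with right translations by $\Gamma_0$, and satisfies $\ip{TJx}{Jx}\le\lambda'\|Jx\|^2$ for all $x\in U$. Then $\N_{T_0}(\lambda)\le[\Gamma:\Gamma_0]\,\N_T(\lambda')$.
\end{lem}
\begin{proof}
The operator $\mathbf 1_{[0,\lambda']}(T)J$ is injective and $\Gamma_0$-equivariant. So the $\Gamma_0$-dimension of $U$ is at most that of the range of $\mathbf 1_{[0,\lambda']}(T)$. Restriction from $\Gamma$ to $\Gamma_0$ multiplies dimensions by the index. See~\cite[Section 1.1]{Luc} for these properties.
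\end{proof}

We recall the structure of $G$ from~\cite[Chapter VIII]{Har}.
\begin{itemize}
\item The generators are involutions, and $\{1,b,c,d\}$ is a Klein four-group.
\item $D=\langle a,d\rangle$ is dihedral of order $8$, and $G=L\rtimes D$, where $L$ is the normal closure of $b$.
\item The stabilizer $\Gamma_0$ of the first level is generated by $b,c,d$ and their conjugates by $a$. By $g\mapsto(g|_0,g|_1)$ it is identified with the subgroup $(L\times L)\rtimes\widetilde D$ of $\Gamma=G\times G$. Here $\widetilde D$ is generated by $\alpha=(a,d)$ and $\alpha'=(d,a)$, and is the graph of an automorphism of $D$.
\end{itemize}
In particular $[\Gamma:\Gamma_0]=8$, and each of $D\times\{1\}$ and $\{1\}\times D$ is a set of representatives of $\Gamma/\Gamma_0$.

Consider the orthogonal projections
\[e=\frac{1+a}2,\qquad f=\frac{1+b+c+d}4,\qquad f'=afa,\]
and the positive elements $\Delta=2-e-f\in\mathbb C[G]$ and $\Delta_0=2-f-f'\in\mathbb C[\Gamma_0]$. Let $\Delta_1,\Delta_2\in\mathbb C[\Gamma]$ be the copies of $\Delta$ in the two factors. In $\mathbb C[\Gamma]$ we have
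\begin{equation}\label{factor}
f=\frac{1+\alpha}2\cdot\frac{1+(1,b)}2,\qquad f'=\frac{1+\alpha'}2\cdot\frac{1+(b,1)}2.
\end{equation}

\begin{lem}\label{half}
$\N_\Delta(\lambda)\le\N_{\Delta_0}(4\lambda)$ for $0<\lambda<1$.
\end{lem}
\begin{proof}
We work in $\ell^2(G)$. Let $x$ be in the range of $\mathbf 1_{[0,\lambda]}(\Delta)$, and put $z=ex$. Since $\|x-z\|^2\le\lambda\|x\|^2$, the map $x\mapsto z$ is injective. We have $e(1-\Delta)^2=efe$, so $e$ commutes with $(1-\Delta)^2$. Therefore
\[\|fz\|^2=\ip{(1-\Delta)^2z}{z}\ge(1-\lambda)^2\|z\|^2.\]
As $az=z$, we get $\ip{\Delta_0z}{z}=2\|(1-f)z\|^2\le4\lambda\|z\|^2$. Now apply Lemma \ref{dimension}, with both groups equal to $G$.
\end{proof}

\begin{prop}\label{decouple}
There is $C>0$ such that $\N_{\Delta_0}(\lambda)\le8\,\N_{\Delta_1+\Delta_2}(\lambda+C\lambda^{7/6})$ for all sufficiently small $\lambda>0$.
\end{prop}
\begin{proof}
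Let $U\subseteq\ell^2(\Gamma_0)\subseteq\ell^2(\Gamma)$ be the range of $\mathbf 1_{[0,\lambda]}(\Delta_0)$ in $\ell^2(\Gamma_0)$, and let $x\in U$ be a unit vector. All implicit constants below are independent of $x$ and $\lambda$. Since $\|x-fx\|^2+\|x-f'x\|^2\le\lambda$, for each fixed $g\in\Gamma_0$ we have
\begin{equation}\label{almost}
\|gx-x\|=O(\lambda^{1/2}).
\end{equation}
Put $y=(fx+f'x)/2=x-\Delta_0x/2$ and $\eta=fx-f'x$. The identities $(f-f')^2=2\Delta_0-\Delta_0^2$, $f(f-f')=f\Delta_0$ and $f'(f'-f)=f'\Delta_0$ give
\begin{equation}\label{eta}
\|\eta\|^2\le2\lambda,\qquad\|f\eta\|\le\lambda,\qquad\|f'\eta\|\le\lambda.
\end{equation}

Let $\Theta=\sum_{g\in D}(1-gbg^{-1})\in\mathbb C[L]$, and let $\Theta_1,\Theta_2\in\mathbb C[\Gamma_0]$ be its copies in the two factors. Set $F_i=\mathbf 1_{[0,\lambda^{1/3}]}(\Theta_i)$. These are commuting projections which preserve $\ell^2(\Gamma_0)$. Moreover, $F_1$ commutes with $D\times G$, and $F_2$ commutes with $G\times D$. By \eqref{almost}, $\ip{\Theta_ix}{x}=O(\lambda)$. Hence
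\begin{equation}\label{filter}
\|F_iy-x\|\le\|y-x\|+\|F_ix-x\|=O(\lambda^{1/3}).
\end{equation}

\textbf{Step 1. The two filters share the energy.} We claim that
\begin{equation}\label{share}
\|F_1\eta\|^2+\|F_2\eta\|^2\le2\lambda+O(\lambda^{4/3}).
\end{equation}
Let $F=F_1F_2$. Since $F_1+F_2\le1+F$, it suffices to show $\|F\eta\|=O(\lambda^{2/3})$.

From $(1-b)^2=2(1-b)\le2\Theta$ we get $\|F(1-(1,b))\|=O(\lambda^{1/6})$. As $F$ commutes with $\alpha$, \eqref{factor} gives
\[\frac{1+\alpha}2F\eta=Ff\eta+\frac{1+\alpha}2F\,\frac{1-(1,b)}2\,\eta.\]
By \eqref{eta}, $\|(1+\alpha)F\eta\|=O(\lambda^{2/3})$. The same argument applies to $\alpha'$, so $\|(2+\alpha+\alpha')F\eta\|=O(\lambda^{2/3})$.

The positive operator $2+\alpha+\alpha'$ belongs to the algebra of the finite group $\widetilde D$. It is therefore bounded below on the orthogonal complement of its kernel. The kernel consists of the vectors on which both $\alpha$ and $\alpha'$ act as $-1$. Now $F\eta=Ffx-Ff'x$ is the difference of an $\alpha$-fixed vector and an $\alpha'$-fixed vector, so it is orthogonal to this kernel. This proves \eqref{share}.

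\textbf{Step 2. A test function for each factor.} Let $\pi_1$, $\pi_2$ and $\widetilde\pi$ be the averages over $D\times\{1\}$, $\{1\}\times D$ and $\widetilde D$. Then $\pi_1\widetilde\pi=\pi_2\widetilde\pi=\pi_1\pi_2$, and $\|\pi_iz\|^2=\|z\|^2/8$ for $z\in\ell^2(\Gamma_0)$. Define
\[y_1=\pi_2F_2y,\qquad y_2=\pi_1F_1y.\]
By \eqref{almost} and \eqref{filter}, both vectors are within $O(\lambda^{1/3})$ of $\pi_1\pi_2x$, and
\begin{equation}\label{close}
\|y_1-y_2\|=O(\lambda^{1/3}),\qquad\|y_1\|^2=\tfrac18+O(\lambda^{1/3}).
\end{equation}

The vector $fx$ is fixed by $(a,d)$, so $\pi_2F_2fx$ is fixed by $(a,1)$. The vector $f'x$ is fixed by $(d,a)$ and $(b,1)$, so $\pi_2F_2f'x$ is fixed by $(d,1)$ and $(b,1)$. Thus these two vectors lie in the ranges of $e$ and $f$, acting in the first factor, and $y_1$ is their midpoint. The quantity $\ip{\Delta_1y_1}{y_1}$ is the sum of the squared distances from $y_1$ to these two ranges. This, and the same argument in the second factor, give
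\begin{equation}\label{each}
\ip{\Delta_1y_1}{y_1}\le\tfrac12\|\pi_2F_2\eta\|^2=\tfrac1{16}\|F_2\eta\|^2,\qquad\ip{\Delta_2y_2}{y_2}\le\tfrac1{16}\|F_1\eta\|^2.
\end{equation}

\textbf{Step 3. A common test function.} Let $\Pi_i=\mathbf 1_{[0,\lambda^{2/3}]}(\Delta_i)$ and $Jx=\Pi_1\Pi_2y_1$. This defines a bounded linear map on $U$ which commutes with right translations by $\Gamma_0$. By \eqref{eta}, \eqref{close} and \eqref{each},
\[\|Jx-y_1\|\le\|(1-\Pi_1)y_1\|+\|(1-\Pi_2)y_2\|+\|y_1-y_2\|=O(\lambda^{1/6}).\]
Hence $\|Jx\|^2=1/8+O(\lambda^{1/6})$, and $J$ is injective for small $\lambda$. Since $\Delta_1$ and $\Delta_2$ commute,
\[\|\Delta_1^{1/2}Jx\|\le\|\Delta_1^{1/2}y_1\|,\qquad\|\Delta_2^{1/2}Jx\|\le\|\Delta_2^{1/2}y_2\|+\lambda^{1/3}\|y_1-y_2\|.\]
Combining these bounds with \eqref{share}, \eqref{close} and \eqref{each}, we obtain
\[\ip{(\Delta_1+\Delta_2)Jx}{Jx}\le\frac\lambda8+O(\lambda^{7/6})\le(\lambda+C\lambda^{7/6})\|Jx\|^2.\]
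Lemma \ref{dimension} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The lower bound follows from Proposition \ref{upper}(1) and Example \ref{exG}, with $2^k$ of order $n^{1/2}$.

For the upper bound, let
\[Z(t)=\ip{\exp(-t\Delta)\delta_1}{\delta_1}=\int_0^\infty t\exp(-t\lambda)\,\N_\Delta(\lambda)\,d\lambda.\]
The corresponding integral for $\Delta_1+\Delta_2$ is $Z(t)^2$. By Lemma \ref{half} and Proposition \ref{decouple}, there is $C'>0$ such that, for all large $t$ and $\kappa(t)=4(1+C't^{-1/12})$,
\[\N_\Delta(\lambda)\le8\,\N_{\Delta_1+\Delta_2}(\kappa(t)\lambda)\qquad\text{for }0<\lambda\le t^{-1/2}.\]
Splitting the integral for $Z(\kappa(t)t)$ at $\lambda=t^{-1/2}$ gives
\[Z(\kappa(t)t)\le8Z(t)^2+\exp(-4t^{1/2}).\]
So the nonincreasing function $Q(t)=9\max\{Z(t),\exp(-t^{1/2})\}$ satisfies $Q(\kappa(t)t)\le Q(t)^2$ for all large $t$.

Since $G$ is infinite, $\Delta$ has trivial kernel in $\ell^2(G)$, and hence $Q(t)\to0$. Choose a large $t_0$ with $Q(t_0)\le\exp(-1)$, and let $t_{j+1}=\kappa(t_j)t_j$. Then $Q(t_j)\le\exp(-2^j)$. Since $t_j\ge4^jt_0$, the product $\prod_j(1+C't_j^{-1/12})$ converges, so $t_j=O(4^j)$. By monotonicity, $Z(t)\le C\exp(-C^{-1}t^{1/2})$ for some $C>0$ and all $t\ge0$.

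Finally, $\mu=(e+f)/2=1-\Delta/2$ is a symmetric probability measure whose support generates $G$, and $0\le\Delta\le2$. Thus $\mu^{*2n}(1)\le Z(n)$. By~\cite{PS}, the bound extends to all the other measures.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L. Alaoglu and G. Birkhoff, General ergodic theorems, Ann. of Math. 41 (1940), 293--309.
\bibitem{BFGM} U. Bader, A. Furman, T. Gelander and N. Monod, Property (T) and rigidity for actions on Banach spaces, Acta Math. 198 (2007), 57--105.
\bibitem{BRS} U. Bader, C. Rosendal and R. Sauer, On the cohomology of weakly almost periodic group representations, J. Topol. Anal. 6 (2014), 153--165.
\bibitem{BCL} K. Ball, E. A. Carlen and E. H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, Invent. Math. 115 (1994), 463--482.
\bibitem{BKN} L. Bartholdi, V. A. Kaimanovich and V. Nekrashevych, On amenability of automata groups, Duke Math. J. 154 (2010), 575--598.
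\bibitem{BV} L. Bartholdi and B. Vir\'ag, Amenability via random walks, Duke Math. J. 130 (2005), 39--56.
\bibitem{Bri} J. Brieussel, Behaviors of entropy on finitely generated groups, Ann. Probab. 41 (2013), 4116--4161.
\bibitem{EZ} A. Erschler and T. Zheng, Growth of periodic Grigorchuk groups, Invent. Math. 219 (2020), 1069--1155.
\bibitem{EZ2} A. Erschler and T. Zheng, Isoperimetric inequalities, shapes of F\o lner sets and groups with Shalom's property $H_{\mathrm{FD}}$, Ann. Inst. Fourier 70 (2020), 1363--1402.
\bibitem{FZ} G. A. Fern\'andez-Alcober and A. Zugadi-Reizabal, GGS-groups: order of congruence quotients and Hausdorff dimension, Trans. Amer. Math. Soc. 366 (2014), 1993--2017.
\bibitem{Gri} R. Grigorchuk, Milnor's problem on the growth of groups and its consequences, in: Frontiers in Complex Dynamics, Princeton Univ. Press, 2014, 705--773.
\bibitem{GS} R. Grigorchuk and Z. \v Suni\'c, Self-similarity and branching in group theory, in: Groups St Andrews 2005, Vol. 1, Cambridge Univ. Press, 2007, 36--95.
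\bibitem{GZ} R. Grigorchuk and A. \.Zuk, On a torsion-free weakly branch group defined by a three state automaton, Internat. J. Algebra Comput. 12 (2002), 223--246.
\bibitem{Har} P. de la Harpe, Topics in Geometric Group Theory, Univ. of Chicago Press, 2000.
\bibitem{JM} K. Juschenko and N. Monod, Cantor systems, piecewise translations and simple amenable groups, Ann. of Math. 178 (2013), 775--787.
\bibitem{JNS} K. Juschenko, V. Nekrashevych and M. de la Salle, Extensions of amenable groups by recurrent groupoids, Invent. Math. 206 (2016), 837--867.
\bibitem{Kai} V. A. Kaimanovich, ``M\"unchhausen trick'' and amenability of self-similar groups, Internat. J. Algebra Comput. 15 (2005), 907--937.
\bibitem{Kig} J. Kigami, Geometry and Analysis of Metric Spaces via Weighted Partitions, Lecture Notes in Math. 2265, Springer, 2020.
\bibitem{Luc} W. L\"uck, $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory, Springer, 2002.
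\bibitem{MB} N. Matte Bon, Subshifts with slow complexity and simple groups with the Liouville property, Geom. Funct. Anal. 24 (2014), 1637--1659.
\bibitem{MNZ} N. Matte Bon, V. Nekrashevych and T. Zheng, Liouville property for groups and conformal dimension, arXiv:2305.14545.
\bibitem{Nek} V. Nekrashevych, Self-Similar Groups, Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.
\bibitem{Nek26} V. Nekrashevych, Conformal dimension and self-similar groups, arXiv:2610.19260.
\bibitem{PS} C. Pittet and L. Saloff-Coste, On the stability of the behavior of random walks on groups, J. Geom. Anal. 10 (2000), 713--737.
\bibitem{SZ} L. Saloff-Coste and T. Zheng, Isoperimetric profiles and random walks on some permutation wreath products, Rev. Mat. Iberoam. 34 (2018), 481--540.
\bibitem{Sas} K. Sasaya, Ahlfors regular conformal dimension of metrics on infinite graphs and spectral dimension of the associated random walks, arXiv:2009.03595.
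\bibitem{Sha} Y. Shalom, Rigidity of commensurators and irreducible lattices, Invent. Math. 141 (2000), 1--54.
\end{thebibliography}
\end{document}
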